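\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\Ca}{\mathcal{C}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FSym}{FSym}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rk}{rk}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\defeq}{\mathrel{\mathop{:}}=}
\renewcommand{\epsilon}{\varepsilon}

\title[Profinite completions of groups of intermediate growth]{Products of finite simple groups that are profinite completions of groups of intermediate growth}
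\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which infinite products of finite alternating groups are profinite completions of finitely generated amenable groups, and which are profinite completions of groups of intermediate growth.
In both cases the condition is that $\Alt(n)$ occurs at most $(n!)^{o(1)}$ times.
The analogous condition is shown to be sufficient for all products of finite simple groups of growing rank.
\end{abstract}
\maketitle

\section{Introduction}

The finite quotients of a finitely generated group $\Gamma$ are recorded by its profinite completion $\widehat{\Gamma}$.
A basic problem is to decide which profinite groups arise in this way, and how the answer changes if the geometry of $\Gamma$ is prescribed.
Products of finite simple groups have long served as a test case.
B.~H.~Neumann~\cite{Neumann37} found finitely generated amenable groups that are dense in products of alternating groups, and Pyber~\cite{Pyber04} used groups with completion $\widehat{\Z} \times \prod_n \Alt(n)^{f(n)}$ to realize a wide range of types of subgroup growth.

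By the \emph{rank} $\rk(S)$ of a non-abelian finite simple group $S$ we mean the largest $n$ such that $S$ is an alternating group of degree $n$ or a classical group of dimension $n$, and $0$ if there is no such $n$.
Kassabov and Nikolov~\cite{KassabovNikolov06} proved that a topologically finitely generated product $\prod_{i=1}^{\infty} S_i$ of non-abelian finite simple groups is the profinite completion of a finitely generated group if and only if $\rk(S_i) \rightarrow \infty$.
For $\prod_{n \geq 5} \Alt(n)^{f(n)}$ the outcome is that $f(n)$ has to be bounded by a fixed power of $n!$.
More recently, Kionke and Schesler~\cite{KionkeSchesler} realized certain products of alternating groups and of special linear groups as completions of amenable groups.
These results leave the following problem open.

\begin{problem}\label{prob:intro}
Which infinite products of non-abelian finite simple groups are profinite completions of finitely generated amenable groups?
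Can such a product be the profinite completion of a group of subexponential growth?
\end{problem}

There is a serious obstacle to the second question.
Groups of intermediate growth with infinitely many simple quotients can be obtained as diagonal products of finite groups, compare~\cite{KassabovPak13}.
However, a diagonal product maps onto the limit of its factors, and it inherits all finite quotients of that limit.
More generally, if $\widehat{\Gamma} = \prod_i S_i$ and $\Gamma$ contains $\bigoplus_i S_i$, then $\Gamma / \bigoplus_i S_i$ is an infinite group without non-trivial finite quotients.
No such group of subexponential growth was known before the work of Nekrashevych~\cite{Nekrashevych18}.
To realize a given product in this way, one needs such a group that is moreover approximated by each of the prescribed factors, in as many ways as the multiplicities demand.
We construct a single group that does this for all of the following products.

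\begin{theorem}\label{thm:main-intro}
Let $(S_i)_{i \in \N}$ be a sequence of non-abelian finite simple groups with $\rk(S_i) \rightarrow \infty$, and let $m_i$ be the number of its terms that are isomorphic to $S_i$.
If $\log m_i / \log \abs{S_i} \rightarrow 0$, then $\prod_{i=1}^{\infty} S_i$ is the profinite completion of a finitely generated residually finite torsion group of intermediate growth.
\end{theorem}

No assumption is made on the fields of definition.
For example, the theorem applies to $\prod_{n \geq 5} \Alt(n)$ and to $\prod_{n \geq 3} \PSL_n(q_n)$ for every sequence $(q_n)$ of prime powers.
For alternating groups the bound on the multiplicities is optimal, which solves Problem~\ref{prob:intro} completely in that case.

\begin{theorem}\label{thm:alt-intro}
Let $P = \prod_{n \geq 5} \Alt(n)^{f(n)}$ be infinite, where $f(n) \in \N_0$.
The following are equivalent.
\begin{enumerate}[label=(\alph*)]
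\item $P$ is the profinite completion of a finitely generated group of intermediate growth.
\item $P$ is the profinite completion of a finitely generated amenable group.
\item $P$ has a dense finitely generated amenable subgroup.
\item For every $\epsilon > 0$ we have $f(n) \leq (n!)^{\epsilon}$ for almost all $n$.
\end{enumerate}
\end{theorem}

For classical groups we prove only the sufficiency of the bound.

The proof of Theorem~\ref{thm:main-intro} starts from the first Grigorchuk group.
We perturb its action infinitely often, each time by attaching new points to a very small set.
Each perturbation rules out some finite quotients and preserves all relations up to a prescribed length.
At every stage we keep a few spare generators, which we can later place at mutually distant sites of a finite action in order to generate a given simple group in many ways.

Several ingredients come from earlier work.
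The growth estimate that we rely on is due to Bartholdi and Erschler~\cite{BartholdiErschler12}, as is the device of placing generators at distant points of a Schreier graph~\cite{BartholdiErschler14}.
Attaching a new point to a transitive action, in order to obtain simple quotients while retaining control of the resulting group, is a technique of Schesler~\cite{Schesler24}.
The computation of the completion in Section~\ref{sec:completion} follows the pattern of~\cite{Pyber04,KassabovNikolov06}.

\section{Perturbing the Grigorchuk group}\label{sec:perturbing}

All actions are on the left.
Let $\Ca = \{0,1\}^{\N}$ and let $\rho = 111\ldots \in \Ca$.
The first Grigorchuk group $\Gr = \langle a,b,c,d \rangle$ acts on $\Ca$.
The generator $a$ changes the first letter, and
\begin{align*}
b(0\xi) &= 0a(\xi), & c(0\xi) &= 0a(\xi), & d(0\xi) &= 0\xi,\\
b(1\xi) &= 1c(\xi), & c(1\xi) &= 1d(\xi), & d(1\xi) &= 1b(\xi).
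\end{align*}
The set $B \defeq \{1,b,c,d\}$ is a Klein four-group.
The \emph{section} $g|_x \in \Gr$ of $g \in \Gr$ at a finite word $x$ is defined by $g(x\xi) = g(x)\, g|_x(\xi)$.
We use the following facts.
The first three can be found in~\cite[Chapter VIII]{delaHarpe00}, and the last one is proved in~\cite{BartholdiErschler12}.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The group $\Gr$ is a torsion group. For any two words $x,x'$ of the same length there is $g \in \Gr$ with $g(x) = x'$ and $g|_x = 1$.
\item\label{G2} For every word $x$ some non-trivial element of $\Gr$ is supported in $x\Ca$.
\item\label{G3} For every $g \in \Gr$ we have $g|_x \in B \cup \{a\}$ whenever $x$ is long enough.
\item\label{G4} There is $\alpha \in (0,1)$ such that the ball of radius $r$ in the permutational wreath product $C_2 \wr_{\Gr\rho} \Gr = (\bigoplus_{\Gr\rho} C_2) \rtimes \Gr$ has at most $\exp(O(r^{\alpha}))$ elements.
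\end{enumerate}

\subsection{Finitely many perturbations}

\begin{definition}
A \emph{site of depth $m$} is a binary word $x = 1^m0v$, where $m$ is divisible by $3$ and $v$ is non-empty.
It is \emph{movable} if $g(x) \neq x$ for some $g \in \Gr$ that is supported in $1^m0\Ca$.
\end{definition}

By~\ref{G2} there are movable sites of every depth divisible by $3$.
If $x$ is a site, then $d$ is the identity on $x\Ca$, whereas $b$ and $c$ map $x\Ca$ to a disjoint set.

Let us fix $j \in \N_0$ and movable sites $u_1,\ldots,u_j$ of strictly increasing depth.
For each $i \leq j$ we introduce two new symbols $q_i,q_i'$, both regarded as words of length $\abs{u_i}$, and we put
\[
\Ca_j \defeq \Ca \sqcup \bigsqcup_{i=1}^{j} (q_i\Ca \sqcup q_i'\Ca).
\]
We let $\Gr$ act trivially on the new copies of $\Ca$.
Let $\tau_i$ be the product of the $3$-cycles $(u_i\xi,\, q_i\xi,\, q_i'\xi)$ over all $\xi \in \Ca$.
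These homeomorphisms have disjoint supports.
We define
\[
t_j \defeq \tau_1 \cdots \tau_j
\quad \text{and} \quad
G_j \defeq \langle a,b,c,t_j \rangle.
\]
For $n \geq \max_i \abs{u_i}$, let $\Omega_n$ be the set of all words of length $n$ of the form $v$, $q_iv$, or $q_i'v$ with $v$ binary.
The sets $x\Ca$ with $x \in \Omega_n$ partition $\Ca_j$.
They are permuted transitively by $G_j$, with sections in $\Gr$.
Hence $G_j \leq \Gr \wr \Sym(\Omega_n)$, and $G_j$ is a torsion group.

Suppose that $g \in G_j$ fixes $\rho$.
By~\ref{G3}, the section of $g$ at $1^n$ lies in $B$ for large $n$.
Taking sections at $1^n$ permutes $B$, so $g$ agrees with a unique element of $B$ on a neighbourhood of $\rho$.
Let $P_j$ be the subgroup of those $g$ for which this element is $1$ or $d$.
It has index $2$ in the stabilizer of $\rho$.

\begin{lemma}\label{lem:sites}
For every $\ell \in \N$ there is $m \in \N$ such that the following hold for all $g \in G_j$ of word length at most $\ell$ and all sites $x,x'$ of depth at least $m$.
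\begin{enumerate}
\item If $g \in P_j$, then $g$ is the identity on $x\Ca$. Otherwise $g(x\Ca) \cap x\Ca = \emptyset$.
\item If $x$ and $x'$ have different depths, then $g(x\Ca) \cap x'\Ca = \emptyset$.
\item We have $g(\rho) \notin x\Ca$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $m$ so large that each of the finitely many elements $g$ either maps $1^m\Ca$ to a disjoint set or agrees on $1^m\Ca$ with an element of $B$.
In the first case $g \notin P_j$ and all claims are clear.
In the second case they follow from the action of $B$ on sites, since $B$ fixes $\rho$ and preserves each set $1^i0\Ca$.
\end{proof}

\subsection{Spare generators}

We fix $k \in \N$, to be specified in Lemma~\ref{lem:involutions}.
Let $F$ be the free group on
\[
\Sigma \defeq \{a,b,c,t,\theta,\sigma_0,\ldots,\sigma_k\}.
\]
Let $\beta_j \colon F \rightarrow G_j$ send $a,b,c$ to the elements of the same name, $t$ to $t_j$, and the remaining letters to $1$.

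\begin{notation}
Given a reduced word $w = s_1^{\epsilon_1} \cdots s_r^{\epsilon_r} \in F$, we write $p_{\nu}$ for its prefix of length $\nu-1$ if $\epsilon_{\nu} = 1$, and for its prefix of length $\nu$ if $\epsilon_{\nu} = -1$.
\end{notation}

Suppose that $\varphi$ is a homomorphism from $F$ to a group containing $G_j$, and write $\varphi(s) = \pi_s \beta_j(s)$ for $s \in \Sigma$.
Then
\begin{equation}\label{eq:expansion}
\varphi(w) = \Big( \prod_{\nu=1}^{r} \beta_j(p_{\nu})\, \pi_{s_{\nu}}^{\epsilon_{\nu}}\, \beta_j(p_{\nu})^{-1} \Big)\, \beta_j(w).
\end{equation}
We now define a group that models all the perturbations $\pi_s$ that we will need.
For a set $Y$, let $Z(Y)$ be the disjoint union of the sets
\[
Z_t = Y \sqcup \{\infty_1,\infty_2\}, \quad
Z_{\theta} = (Y \times \{0,1,2\}) \sqcup \{\infty\}, \quad
Z_{\sigma_i} = Y \times \{1,2\},
\]
where $0 \leq i \leq k$.
For $y \in Y$ we consider the permutations
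\begin{align*}
\lambda_t(y) &\defeq (y,\infty_1,\infty_2) && \text{of } Z_t,\\
\lambda_{\theta}(y) &\defeq \big((y,0),\infty\big)\big((y,1),(y,2)\big) && \text{of } Z_{\theta},\\
\lambda_{\sigma_i}(y) &\defeq \big((y,1),(y,2)\big) && \text{of } Z_{\sigma_i},
\end{align*}
and we put $\lambda_s(y) \defeq 1$ for $s \in \{a,b,c\}$.

Let $Y_j \defeq G_j/P_j$, with base point $y_j = P_j$.
The group $G_j$ acts on $Z(Y_j)$, fixing the three points at infinity.
Writing $\FSym$ for the group of finitely supported permutations, we define
\[
\kappa_j \colon F \rightarrow \FSym(Z(Y_j)) \rtimes G_j, \quad s \mapsto \lambda_s(y_j)\beta_j(s),
\]
and $K_j \defeq \kappa_j(F)$.

\begin{lemma}\label{lem:transfer}
Let $w \in \ker \kappa_j$.
Suppose that each prefix $p$ of $w$ is assigned a point $z(p)$ of some set, in such a way that $z(p) = z(p')$ if and only if $\beta_j(p^{-1}p') \in P_j$.
Then $\beta_j(w) = 1$, and for every $s \in \Sigma$ we have
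\[
\prod_{\nu \,:\, s_{\nu} = s} \lambda_s(z(p_{\nu}))^{\epsilon_{\nu}} = 1.
\]
\end{lemma}
\begin{proof}
For $z(p) = \beta_j(p)y_j$ this follows from~\eqref{eq:expansion}, since the sets $Z_s$ are disjoint.
Whether the product is trivial depends only on which of the points $z(p)$ coincide.
\end{proof}

\begin{lemma}\label{lem:growth}
The group $K_j$ is a torsion group of subexponential growth.
\end{lemma}
\begin{proof}
It is a torsion group because $G_j$ and $\FSym(Z(Y_j))$ are.
For large $n$ we have an embedding
\[
C_2 \wr_{G_j\rho} G_j \leq (C_2 \wr_{\Gr\rho} \Gr) \wr \Sym(\Omega_n).
\]
By~\ref{G4}, balls of radius $r$ in the left-hand group thus have at most $\exp(O(r^{\alpha}))$ elements.
For a word $w$ of length at most $r$, let $T(w)$ be the set of points $\beta_j(p)\rho$, where $p$ is a prefix of $w$.
Inserting the lamp generator at $\rho$ between the letters of $w$, we see that $(\mathbf{1}_A, \beta_j(w))$ has length at most $2r+1$ for every subset $A \subseteq T(w)$.
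It follows that $\abs{T(w)} = O(r^{\alpha})$, and that the pair $(T(w),\beta_j(w))$ takes at most $\exp(O(r^{\alpha}))$ values.

The natural map $Y_j \rightarrow G_j\rho$ is two-to-one.
By~\eqref{eq:expansion}, the permutation $\kappa_j(w)\beta_j(w)^{-1}$ is therefore supported in a set of size $O(r^{\alpha})$ that is determined by $T(w)$.
Hence $\kappa_j(w)$ takes at most $\exp(O(r^{\alpha} \log r))$ values.
\end{proof}

\begin{lemma}\label{lem:alternating}
If $j \geq 1$, then $\kappa_j(a)$ lies in a subgroup of $K_j$ that is isomorphic to $\Alt(2^{\abs{u_j}}+2)$.
\end{lemma}
\begin{proof}
We write $u,q,q',\tau$ for $u_j,q_j,q_j',\tau_j$, and we regard $G_j$ as a subgroup of the semidirect product.
Then $\Gr \leq K_j$.
Let $g \in \Gr$ witness that $u$ is movable.
It commutes with $\tau_i$ for $i < j$.
The elements $g,\tau_1,\ldots,\tau_j$ are the identity near $\rho$, so they fix $y_j$ and commute with $\lambda_t(y_j)$.
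Consequently $K_j$ contains
\[
\gamma \defeq \kappa_j(t)^{-1} g\, \kappa_j(t) g^{-1} = \tau^{-1} g \tau g^{-1}
\quad \text{and} \quad
\kappa_j(t) \gamma \kappa_j(t)^{-1} = \tau \gamma \tau^{-1}.
\]
Both elements are supported in the union of the four-element sets $\{u\xi, g(u\xi), q\xi, q'\xi\}$, on which they act as the $3$-cycles $(g(u\xi),u\xi,q'\xi)$ and $(g(u\xi),q\xi,u\xi)$, respectively.
These $3$-cycles generate $\Alt(4)$, so $\tau \in K_j$.

By~\ref{G1}, for every binary word $x$ of length $\abs{u}$ some $\Gr$-conjugate of $\tau$ is the product of the $3$-cycles $(x\xi,q\xi,q'\xi)$.
These conjugates generate the alternating group on $\{0,1\}^{\abs{u}} \cup \{q,q'\}$, acting by replacement of prefixes.
This group contains $a$, since $\abs{u} \geq 2$.
\end{proof}

\subsection{Passing to the limit}

The next lemma says that one further perturbation is invisible to short relations.

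\begin{lemma}\label{lem:step}
Let $\ell \in \N$.
If $u_{j+1}$ is a movable site of sufficiently large depth, then every $w \in \ker \kappa_j$ of length at most $\ell$ lies in $\ker \kappa_{j+1}$.
\end{lemma}
\begin{proof}
Take the depth larger than those of $u_1,\ldots,u_j$ and at least the number $m$ from Lemma~\ref{lem:sites}.
We write $u,q,q',\tau$ for the objects with index $j+1$, and we let $G_j$ act trivially on $q\Ca \sqcup q'\Ca$.
Then~\eqref{eq:expansion} applies to $\varphi = \beta_{j+1}$, with $\pi_t = \tau$ and $\pi_s = 1$ for $s \neq t$.

For a prefix $p$ of $w$, let $z(p)$ be the map $\Ca \rightarrow \Ca_j$, $\xi \mapsto \beta_j(p)(u\xi)$.
If $p,p'$ are prefixes, then $p^{-1}p'$ has length at most $\ell$.
By Lemma~\ref{lem:sites}(1), the maps $z(p)$ and $z(p')$ are equal if $\beta_j(p^{-1}p') \in P_j$, and they have disjoint images otherwise.
Moreover, $\beta_j(p)\tau\beta_j(p)^{-1}$ is the product of the $3$-cycles $(z(p)(\xi),q\xi,q'\xi)$.
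Applying Lemma~\ref{lem:transfer} with $s = t$ for each $\xi$ separately, we obtain $\beta_{j+1}(w) = 1$.

By Lemma~\ref{lem:sites}(3), the points $\beta_j(v)\rho$ with $\abs{v} \leq \ell$ avoid the support of $\tau$, which is closed.
Induction on $\abs{v}$ shows that $\beta_j(v)$ and $\beta_{j+1}(v)$ agree near $\rho$ for all such $v$.
In particular, $\beta_j(v) \in P_j$ if and only if $\beta_{j+1}(v) \in P_{j+1}$.
We can therefore also apply Lemma~\ref{lem:transfer} to the points $\beta_{j+1}(p)y_{j+1}$.
Together with~\eqref{eq:expansion} for the index $j+1$, this gives $\kappa_{j+1}(w) = 1$.
\end{proof}

Recall that the \emph{growth rate} of a group with a finite generating set is $\lim_r v(r)^{1/r} = \inf_r v(r)^{1/r}$, where $v(r)$ is the size of the ball of radius $r$.
We now choose numbers $\ell_0 < \ell_1 < \ldots$ and sites $u_1,u_2,\ldots$ alternately.
Given $K_j$, let $R_j$ be the set of words of length at most $\ell_j$ in $\ker \kappa_j$, and let
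\[
\Delta_j \defeq \langle \Sigma \mid R_j \rangle.
\]
We take $\ell_j$ so large that the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $j = 0$, then $\Sigma \setminus \{a\}$ generates a finite subgroup of $\Delta_j$.
\item\label{R2} If $j \geq 1$, then $a$ lies in a homomorphic image of $\Alt(2^{\abs{u_j}}+2)$ in $\Delta_j$.
\item\label{R3} If $j \geq 1$, then $\Delta_j$ has growth rate at most $1+1/j$, and all words of length at most $j$ have finite order in $\Delta_j$.
\end{enumerate}
Each condition follows from finitely many relations of $K_j$.
For~\ref{R1}, note that $\kappa_0(\Sigma \setminus \{a\})$ lies in the locally finite group $\FSym(Z(Y_0)) \rtimes B$.
For~\ref{R2} we use Lemma~\ref{lem:alternating}.
For~\ref{R3} we use Lemma~\ref{lem:growth}: some ball of radius $r$ in $K_j$ has at most $(1+1/j)^r$ elements, and the corresponding ball in $\Delta_j$ has the same size once $\ell_j \geq 2r$.

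Having fixed $\ell_j$, we choose $u_{j+1}$ according to Lemma~\ref{lem:step} with $\ell = \ell_j$.
This guarantees that $R_0 \subseteq R_1 \subseteq \ldots$, and we put $\Delta \defeq \langle \Sigma \mid \bigcup_j R_j \rangle$.

\begin{lemma}\label{lem:finite-completion}
The group $\Delta$ has only finitely many subgroups of finite index.
\end{lemma}
\begin{proof}
Since $\abs{u_j} \rightarrow \infty$, condition~\ref{R2} shows that every homomorphism from $\Delta$ to a finite group kills $a$.
By~\ref{R1}, the normal closure of $a$ has finite index.
\end{proof}

\section{Mapping onto finite simple groups}

In this section we show that each $\Delta_j$ maps in many ways onto every finite simple group of large rank.

\subsection{Alternating and classical groups}

In order to treat all cases at once, we use the word \emph{space} for a finite set, a finite vector space, or a finite vector space with a non-degenerate alternating, hermitian, or quadratic form.
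Quadratic forms are required to have non-degenerate polarization.
The dimension of a set is its cardinality.
The symbol $\oplus$ denotes the disjoint union, direct sum, or orthogonal sum of spaces of the same kind over the same field, and $V^r$ is the sum of $r$ copies of $V$.

Let $E(V)$ be the derived subgroup of the automorphism group of $V$, and let $S(V)$ be the quotient of $E(V)$ by its centre.
We regard $E(V)$ as a subgroup of $E(V \oplus V')$.
Let $H$ denote the hyperbolic plane if there is a form, and the space of dimension $2$ otherwise.
We use the following standard facts, see~\cite[Chapter 2]{KleidmanLiebeck90}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $\dim V \geq 10$, then $E(V)$ is perfect and $S(V)$ is simple. The centre of $E(V)$ consists of scalars, and is trivial for sets. Every finite simple group of rank $n \geq 11$ is some $S(V)$ with $\dim V \geq n-1$.
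\item\label{S2} Every space has the form $H^r \oplus A$ with $\dim A \leq 2$. Every space $W$ is a summand of $H^{\dim W}$.
\item\label{S3} If $n = \dim V \geq 10$, then, up to absolute constant factors, $\log \abs{E(V)}$ and $\log \abs{S(V)}$ equal $n \log n$ for sets and $n^2 \log q$ for vector spaces over the field with $q$ elements.
\end{enumerate}

\begin{lemma}\label{lem:overlap}
Let $V = A_1 \oplus A_0 \oplus A_2$, where $H^5$ is a summand of $A_0$.
Then $E(V)$ is generated by $E(A_1 \oplus A_0)$ and $E(A_0 \oplus A_2)$.
\end{lemma}
\begin{proof}
For sets, $E(V)$ is generated by the $3$-cycles through two given points of $A_0$.
For vector spaces without a form, choose a basis adapted to the decomposition.
Then $E(V)$ is generated by the elementary matrices whose row or column belongs to a given basis vector of $A_0$.

In the remaining cases choose a hyperbolic pair $e,f \in A_0$.
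Let $Q_e(V) \leq E(V)$ be the unipotent radical of the stabilizer of $\langle e \rangle$.
It consists of the isometries that fix $e$ and act trivially on $e^{\perp}/\langle e \rangle$.
Sending $g$ to the component of $g(f)$ in $\langle e,f \rangle^{\perp}$ is an epimorphism $Q_e(V) \rightarrow \langle e,f \rangle^{\perp}$.
Its kernel acts trivially on $\langle e,f \rangle^{\perp}$, and hence lies in $Q_e(A_0)$.
Thus $Q_e(V)$ is generated by $Q_e(A_1 \oplus A_0)$ and $Q_e(A_0 \oplus A_2)$, and likewise for $f$.
The subgroup $\langle Q_e(V),Q_f(V) \rangle$ is normalized by the common Levi factor of the two opposite parabolic subgroups.
It is therefore normalized by both parabolic subgroups, and so by $E(V)$.
As it is not central, it equals $E(V)$.
\end{proof}

\begin{lemma}\label{lem:involutions}
There is an absolute constant $k$ such that, for every space $U$ of dimension at least $10$, the group $E(U^4)$ is generated by $k$ involutions.
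Moreover, $E(U^4)$ contains at least $\abs{E(U)}$ involutions.
\end{lemma}
\begin{proof}
Let $\iota \in E(U^4)$ permute the four summands as $(1,2)(3,4)$.
Its conjugates by the elements $(g,1,1,1)$ with $g \in E(U)$ are pairwise different.
They agree on the last two summands, so they remain different in $S \defeq S(U^4)$.
By~\ref{S3}, the conjugacy class $\mathcal{K}$ of $\iota$ in $S$ has the property that $\log \abs{S} / \log \abs{\mathcal{K}}$ is bounded by an absolute constant.

Liebeck and Shalev~\cite[Theorem 1.1]{LiebeckShalev01} proved that there is an absolute constant $C$ such that $\mathcal{K}^r = S$ for all $r \geq C \log \abs{S} / \log \abs{\mathcal{K}}$, whenever $\mathcal{K}$ is a non-trivial conjugacy class of a non-abelian finite simple group $S$.
Since alternating and classical simple groups are generated by two elements~\cite{Steinberg62}, boundedly many conjugates of $\iota$ generate $E(U^4)$ modulo its centre.
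They generate $E(U^4)$ because this group is perfect.
\end{proof}

From now on, the number $k$ in Section~\ref{sec:perturbing} is the constant from Lemma~\ref{lem:involutions}.

\subsection{Counting epimorphisms}

\begin{proposition}\label{prop:many}
For every $j$ there are $\delta_j > 0$ and $r_j \in \N$ with the following property.
If $S$ is a non-abelian finite simple group of rank at least $r_j$, then $\Delta_j$ has at least $\abs{S}^{\delta_j}$ normal subgroups with quotient isomorphic to $S$.
\end{proposition}
\begin{proof}
Let $m$ be given by Lemma~\ref{lem:sites} for $G_j$ and $\ell = \ell_j$.
For $s \in \{\theta,\sigma_0,\ldots,\sigma_k\}$ choose sites $x_s$ of pairwise different depths, all at least $m$, and of a common length $n \geq \max_{i \leq j} \abs{u_i}$.
Put $\Omega \defeq \Omega_n$ and $N \defeq \abs{\Omega}$.
These data depend only on $j$.

Let $S = S(V)$, where $V = H^r \oplus A$ with $\dim A \leq 2$ and $r$ large.
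Write $r = 4Nh + e$ with $5 \leq e < 4N+5$, and put
\[
U \defeq H^h, \quad M \defeq U^4, \quad W \defeq H^e \oplus A.
\]
Then
\[
V = W \oplus \bigoplus_{x \in \Omega} M_x,
\]
where each $M_x$ is a copy of $M$.
Since $\dim W$ is bounded in terms of $N$, for large $r$ we can use~\ref{S2} to fix a decomposition $M = W_0 \oplus W_1 \oplus W_2 \oplus M'$ in which each $W_i$ is a copy of $W$.

We let $G_j$ act on $V$ by permuting the summands $M_x$ and fixing $W$ pointwise.
Each of its elements induces an even permutation of the $4N$ copies of $U$, and hence acts as an element of $E(V)$.
Choose involutions $\iota_1,\ldots,\iota_k$ that generate $E(M)$, and let $\iota_0 \in E(M)$ be an arbitrary involution.
For $x \in \Omega$, let $\pi_{\sigma_i}(x)$ act as $\iota_i$ on $M_x$ and trivially on the other summands.
Let $\pi_{\theta}(x)$ interchange $W$ with the copy of $W_0$ in $M_x$, interchange the copies of $W_1$ and $W_2$ in $M_x$, and fix the remaining summands.
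This is an even permutation of four copies of $W$, so it also lies in $E(V)$.
We define $\varphi \colon F \rightarrow E(V)$ by letting $a,b,c,t$ act through $\beta_j$ and setting $\varphi(s) \defeq \pi_s(x_s)$ for the other letters.

We first check that $\varphi$ kills every $w \in R_j$.
The element $\beta_j(p)$ conjugates $\pi_s(x_s)$ to $\pi_s(\beta_j(p)x_s)$.
By Lemma~\ref{lem:sites}(2), we have $\beta_j(p)x_s \neq \beta_j(p')x_{s'}$ whenever $s \neq s'$ and $p,p'$ are prefixes of $w$.
Only the elements $\pi_{\theta}(x)$ move $W$.
Hence factors in~\eqref{eq:expansion} that belong to different letters commute.
For a fixed letter $s$, Lemma~\ref{lem:sites}(1) allows us to apply Lemma~\ref{lem:transfer} to $z(p) = \beta_j(p)x_s \in \Omega$.
The assignment $\lambda_s(x) \mapsto \pi_s(x)$ extends to a homomorphism on $\langle \lambda_s(x) : x \in \Omega \rangle$.
Indeed, for $s = \sigma_i$ the $\lambda_s(x)$ form a basis of an elementary abelian $2$-group.
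For $s = \theta$ the homomorphism comes from permuting the copies of $W$ indexed by $(\Omega \times \{0,1,2\}) \sqcup \{\infty\}$.
Thus the factors belonging to each letter have trivial product, and $\varphi(w) = 1$.

Next we show that $L \defeq \langle \varphi(\Sigma \setminus \{\sigma_0\}) \rangle$ equals $E(V)$.
As $G_j$ is transitive on $\Omega$, the group $L$ contains $\pi_{\theta}(x)$ and $\pi_{\sigma_1}(x),\ldots,\pi_{\sigma_k}(x)$ for every $x \in \Omega$.
It therefore contains $E(M_x)$ and its conjugate by $\pi_{\theta}(x)$.
Lemma~\ref{lem:overlap}, with $A_0$ the copy of $W_1 \oplus W_2 \oplus M'$ in $M_x$, gives $E(M_x \oplus W) \leq L$.
Repeated use of Lemma~\ref{lem:overlap} with $A_0 = W$ now gives $L = E(V)$.

Each choice of $\iota_0$ thus yields an epimorphism $\Delta_j \rightarrow S$.
Suppose that two of these have the same kernel.
Then they differ by an automorphism of $S$ that fixes the images of $\Sigma \setminus \{\sigma_0\}$, so they are equal.
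The two elements $\pi_{\sigma_0}(x_{\sigma_0})$ then differ by a central element.
Since both fix $W$ pointwise, they coincide.
By Lemma~\ref{lem:involutions} we obtain at least $\abs{E(U)}$ different kernels.
For large $r$ we have $\dim U \geq \dim V/(5N)$, and~\ref{S3} shows that $\abs{E(U)} \geq \abs{S}^{\delta_j}$ for some $\delta_j > 0$ depending only on $N$.
\end{proof}

\section{Realizing products as completions}\label{sec:completion}

\subsection{The general case}

\begin{lemma}\label{lem:diagonal}
Let $(N_i)_{i \in \N}$ be pairwise different normal subgroups of $F$ such that each $S_i \defeq F/N_i$ is a non-abelian finite simple group.
Suppose that, for each $j$, we have $R_j \subseteq N_i$ for almost all $i$.
Then $\prod_{i} S_i$ is the profinite completion of a finitely generated residually finite torsion group of subexponential growth.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the image of $F$ in $\prod_i S_i$.
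For each $j$, splitting off finitely many factors embeds $\Gamma$ in the product of a finite group and a quotient of $\Delta_j$, compatibly with the generators.
By~\ref{R3}, the group $\Gamma$ is a torsion group of growth rate $1$.

Since the $N_i$ are different and the $S_i$ are non-abelian simple, $\Gamma$ maps onto every finite subproduct.
The normal subgroup $D \defeq \Gamma \cap \bigoplus_i S_i$ of $\Gamma$ is therefore normal in $\bigoplus_i S_i$.
Hence $D = \bigoplus_{i \in J} S_i$ for some $J \subseteq \N$.
By assumption, $\Gamma/D$ is a quotient of $\Delta$.
For $i \notin J$ the projection $\Gamma \rightarrow S_i$ factors through $\Gamma/D$, so Lemma~\ref{lem:finite-completion} implies that $\N \setminus J$ is finite.

By the same lemma, $\Gamma/D$ has a smallest subgroup of finite index, say $\Gamma_1/D$.
It has no non-trivial finite quotient.
Thus $\Gamma_1$ is finitely generated and satisfies
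\[
\bigoplus_{i \in J} S_i \leq \Gamma_1 \leq \prod_{i \in J} S_i.
\]
Let $\psi$ be a homomorphism from $\Gamma_1$ to a finite group.
Since $F$ is finitely generated, we have $\abs{S_i} \rightarrow \infty$.
So there is a finite set $J_0 \subseteq J$ such that $\psi$ kills $D_0 \defeq \bigoplus_{i \in J \setminus J_0} S_i$.
We have $\Gamma_1 = \prod_{i \in J_0} S_i \times \Gamma_2$, where $\Gamma_2$ is the kernel of the projection to the factors in $J_0$.
As $\Gamma_2/D_0 \cong \Gamma_1/D$ has no non-trivial finite quotient, $\psi$ kills $\Gamma_2$.
This proves $\widehat{\Gamma}_1 = \prod_{i \in J} S_i$.
The group $\Gamma_1 \times \prod_{i \notin J} S_i$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-intro}]
For each fixed $j$, the inequalities
\[
\rk(S_i) \geq \max\{j, r_j\}
\quad \text{and} \quad
m_i \leq \abs{S_i}^{\delta_j}
\]
hold for almost all $i$.
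We may discard finitely many factors, since they can be restored afterwards as a direct factor.
So we can assume that for each $i$ there is a largest $j = j(i)$ that satisfies both inequalities.
It depends only on the isomorphism type of $S_i$, and $j(i) \rightarrow \infty$.
By Proposition~\ref{prop:many} there are pairwise different normal subgroups $N_i$ of $F$ with $F/N_i \cong S_i$ and $R_{j(i)} \subseteq N_i$.
Since the sets $R_j$ increase, Lemma~\ref{lem:diagonal} applies.
The resulting group is an infinite finitely generated torsion group, and hence is not virtually nilpotent.
By Gromov's theorem~\cite{Gromov81}, its growth is not polynomial.
\end{proof}

\subsection{The alternating case}

It remains to bound the number of alternating quotients of an amenable group.
The bound comes from the well-known hyperfiniteness of finite actions of amenable groups.
We include a proof, using the coupling by a random order from~\cite{Broder97}.

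\begin{lemma}\label{lem:amenable}
Let $\Gamma$ be a finitely generated amenable group.
The number of conjugacy classes of homomorphisms $\Gamma \rightarrow \Sym(n)$ is $(n!)^{o(1)}$.
\end{lemma}
\begin{proof}
Let $X$ be a finite generating set and let $\epsilon > 0$.
Choose a non-empty finite set $\Phi \subseteq \Gamma$ with $\abs{\Phi \mathbin{\triangle} \Phi s} \leq \epsilon \abs{\Phi}$ for all $s \in X$.
Consider an action of $\Gamma$ on $[n] = \{1,\ldots,n\}$.
For $x \in [n]$ put
\[
A_x \defeq \big\{\, (z,i) \in [n] \times \N \;\big|\; 1 \leq i \leq \abs{\{ g \in \Phi : gx = z \}} \,\big\}.
\]
Then $\abs{A_x} = \abs{\Phi}$ and $\abs{A_x \mathbin{\triangle} A_{sx}} \leq \epsilon \abs{\Phi}$ for $s \in X$.
Order $\bigcup_x A_x$ uniformly at random and let $\mu(x) \defeq \min A_x$.
We have $\mu(x) \neq \mu(sx)$ only if the minimum of $A_x \cup A_{sx}$ lies in $A_x \mathbin{\triangle} A_{sx}$, which has probability at most $\epsilon$.
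So for some order there are at most $\epsilon \abs{X} n$ pairs $(s,x)$ with $\mu(x) \neq \mu(sx)$.

If $\mu(x) = (z,i)$, then $x \in \Phi^{-1}z$.
Thus the fibres of $\mu$ have at most $\abs{\Phi}$ elements.
After conjugating the action we may assume that they are intervals.
Then $\abs{sx-x} < \abs{\Phi}$ for all but at most $\epsilon \abs{X} n$ pairs $(s,x)$.
Such an action can be specified by recording, for each pair, either the difference $sx-x$ or the fact that the pair is exceptional, and then recording $sx$ for the exceptional pairs.
This leaves at most $(2\abs{\Phi})^{\abs{X} n}\, n^{\epsilon \abs{X} n}$ possibilities.
As $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt-intro}]
Groups of subexponential growth are amenable, so (a) implies (b).
The image of a group in its profinite completion is dense, so (b) implies (c).
If $\Gamma$ is dense in $P$, then its projections to the $f(n)$ factors $\Alt(n)$ have pairwise different kernels, and are therefore pairwise non-conjugate.
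Hence (c) implies (d) by Lemma~\ref{lem:amenable}.
Finally, (d) implies (a) by Theorem~\ref{thm:main-intro}.
\end{proof}

\end{document}
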